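\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\HH}[1]{(S^3\times S^1)^{\# #1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}

\title{Tightly triangulated 4-manifolds with prescribed Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bagchi, Datta and Spreer proved that a closed 3-manifold with a tight triangulation is a sphere with $k$ handles, where $80k+1$ is a perfect square. We show that in dimension four all arithmetic restrictions of this kind disappear once the second Betti number passes a threshold, and we locate the threshold up to a constant factor. There is a constant $c>0$ such that, if $N$ is any simply connected non-spin smooth closed 4-manifold and $6\sqrt g\le\beta_2(N)\le cg$, then the topological manifold $N\#(S^3\times S^1)^{\#g}$ has a tight triangulation. The number 6 cannot be replaced by $1/2$. In consequence, a simply connected non-spin closed topological 4-manifold becomes tightly triangulable after adding handles if and only if it is smoothable. We also obtain a partial result for spin manifolds.
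\end{abstract}

\noindent{\small{\em MSC 2020\,:} 57Q15, 05E45, 05B30.

\noindent{\em Keywords:} Tight triangulations; Triangulations of 4-manifolds; Chordal graphs; Graph decompositions.}

\section{Introduction}

Simplicial complexes are assumed to be finite. We write $X[A]$ for the subcomplex of $X$ induced on a set $A$ of vertices, $f_i(X)$ for the number of $i$-faces, and $\beta_i$ for Betti numbers. By a {\em triangulated $4$-manifold} we mean a simplicial complex whose carrier is a closed connected 4-manifold. By the Poincar\'e conjecture its vertex links are 3-spheres, so it is a PL manifold and is smoothable. Its 4-faces are called {\em facets}, and we put
\[
g_2(X)=f_1(X)-5f_0(X)+15 .
\]
A complex is {\em neighbourly} if its graph is complete. A neighbourly triangulated 4-manifold with $n$ vertices has $g_2=\binom{n-5}{2}$.

Let $\FF$ be a field. A connected complex $X$ is {\em $\FF$-tight} \cite{Ku} if $H_*(X[A];\FF)\to H_*(X;\FF)$ is injective for all $A$. We call it {\em tight} if this holds for every field. K\"uhnel and Lutz \cite{KL} conjectured that an $\FF$-tight triangulation of a closed manifold minimizes every $f_i$ among the triangulations of that manifold.

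The basic problem of the subject is to find out which manifolds have tight triangulations. In dimension three, Bagchi, Datta and Spreer \cite{BDS1,BDS2} showed that every $\FF$-tight closed manifold is stacked. They deduced that it is a connected sum of $k\ge0$ sphere bundles over the circle, with $80k+1$ a perfect square. In dimension four, several stacked examples have been constructed (see \cite{DS,BDSS}), and these have $\beta_2=0$. As far as we know, the published examples with $\beta_2>0$ triangulate just three manifolds. They are K\"uhnel's 9-vertex complex projective plane $\CP_9$ \cite{KB}, the 16-vertex K3 surface $K3_{16}$ of Casella and K\"uhnel \cite{CK}, and a 15-vertex connected sum of five copies of $\CP$ with the twisted $S^3$-bundle over the circle \cite{KL}. Our main result is that tight triangulations fill a whole region of Betti numbers, without gaps.

\begin{theorem}\label{theo:main}
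There is a constant $c>0$ with the following property. Let $N$ be a simply connected non-spin smooth closed $4$-manifold, and let $g$ be a positive integer such that
\[
6\sqrt g\ \le\ \beta_2(N)\ \le\ cg .
\]
Then the topological manifold $N\#\HH{g}$ has a tight triangulation. In fact, it has tight triangulations with at least $\lfloor\beta_2(N)/(6\sqrt g)\rfloor$ different numbers of vertices.
\end{theorem}

In particular, one manifold can have tight triangulations with arbitrarily many different vertex numbers, so the K\"uhnel--Lutz conjecture does not hold in dimension four. Theorem \ref{theo:main} comes from the following statement, which prescribes both the PL type and the number of vertices.

\begin{theorem}\label{theo:exact}
There are constants $c_0>0$ and $n_0$ with the following property. Let $b^+,b^-,g,n$ be non-negative integers, and put $b=b^++b^-$. If $n\ge n_0$, $b\le c_0n^2$ and
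\[
15g+6b\ \le\ \binom{n-5}{2}\ \le\ 15g+7b ,
\]
then the PL manifold $(\CP)^{\#b^+}\#(\CPb)^{\#b^-}\#\HH{g}$ has a tight triangulation with $n$ vertices.
\end{theorem}

There is a necessary condition of the same shape. Recall that a graph is {\em chordal} if it has no induced cycle of length $\ge4$. We call a triangulated 4-manifold $M$ {\em locally chordal} if the graph of each vertex link is chordal and each 3-cycle in a vertex link bounds a triangle of $M$.

\begin{theorem}\label{theo:char}
Let $M$ be an $n$-vertex triangulated $4$-manifold with free fundamental group. Then $M$ is $\FF$-tight if and only if it is $\FF$-orientable, neighbourly and locally chordal. In this case its Betti numbers over $\FF$ satisfy
\[
15\beta_1\ \le\ \binom{n-5}{2}\ \le\ 15\beta_1+10\beta_2 .
\]
\end{theorem}

The left inequality is known \cite{Wa,NS}. The right one shows that the lower bound in Theorem \ref{theo:main} has the correct order of magnitude.

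\begin{corollary}\label{coro:sharp}
For infinitely many $g$, no closed $4$-manifold with free fundamental group of rank $g$ and $\beta_2\le\frac12\sqrt g$ has an $\FF$-tight triangulation.
\end{corollary}

If the number of handles is allowed to vary, then the non-spin case has a complete answer.

\begin{corollary}\label{coro:stable}
For a simply connected non-spin closed topological $4$-manifold $N$, the following are equivalent.
\begin{enumerate}
\item[{\rm(a)}] $N\#\HH{g}$ has a tight triangulation for some $g$.
\item[{\rm(b)}] $N\#\HH{g}$ has a tight triangulation for infinitely many $g$.
\item[{\rm(c)}] $N$ is smoothable.
\end{enumerate}
\end{corollary}

For a smooth spin manifold with signature $\sigma$, the number $\beta_2-\frac{11}{8}|\sigma|$ is an even integer, and the $11/8$-conjecture predicts that it is non-negative. We can handle every second value, apart from small ones.

\begin{corollary}\label{coro:spin}
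Let $N$ be a simply connected spin smooth closed $4$-manifold for which $\beta_2-\frac{11}{8}|\sigma|$ is a multiple of $4$ and is at least $176$. Then the topological manifold $N\#\HH{g}$ has a tight triangulation for infinitely many $g$.
\end{corollary}

The existence proofs have two ingredients. The first is a completion theorem (Theorem \ref{theo:completion}), which turns a connected sum of up to $c_0n^2$ small triangulations into a neighbourly $n$-vertex triangulation by adding handles. Its proof combines Walkup's handle additions \cite{Wa}, the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and a graph decomposition theorem from \cite{GKLMO}. The second is the observation that $\CP_9$ and the 10-vertex triangulation of $\CP$ due to Banchoff and K\"uhnel \cite{BK} are both locally chordal, while their values of $g_2$ differ by one.

These results fall short of a classification of tight 4-manifolds. They say nothing about fundamental groups that are not free. They give no examples with $\beta_2>c\beta_1$, and so they leave open whether there are infinitely many simply connected tight 4-manifolds. Nor do we know whether the congruence in Corollary \ref{coro:spin} is needed.

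\begin{question}
Does $(S^2\times S^2)\#\HH{g}$ have a tight triangulation for some $g$?
\end{question}

\section{Proofs}

We shall use two results from the literature. The first is \cite[Theorem 3.5]{BDS1}, together with Lemmas 2.2 and 2.5 of that paper.

\begin{theorem}\label{theo:BDS}
An $\FF$-tight triangulated closed manifold is neighbourly and $\FF$-orientable. If $x$ is a vertex of an $\FF$-tight complex $X$ and $C$ is an induced cycle of its link, then $x$ and the vertices of $C$ induce a neighbourly closed surface in $X$.
\end{theorem}

The second is a special case of the bound $1-10^{-4}\chi(H)^{-3/2}$ for the decomposition threshold of a graph $H$, proved by Glock, K\"uhn, Lo, Montgomery and Osthus \cite[Section 1.2]{GKLMO}. It is essential for us that the constant $10^{-6}$ below does not depend on $H$.

\begin{theorem}\label{theo:GKLMO}
Let $H$ be a $10$-colourable graph whose degrees have greatest common divisor $1$, and let $n$ be large in terms of $H$. Let $G$ be an $n$-vertex graph of minimum degree at least $(1-10^{-6})n$ such that $f_1(H)$ divides $f_1(G)$. Then the edges of $G$ can be partitioned into copies of $H$.
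\end{theorem}

We begin with a criterion for tightness.

\begin{lemma}\label{lem:tight}
An $\FF$-orientable, neighbourly, locally chordal triangulated $4$-manifold $M$ is $\FF$-tight.
\end{lemma}

\begin{proof}
Injectivity in degree 0 follows from neighbourliness, and in degree 4 it is automatic. Let $A$ be a set of vertices, and let $x\notin A$ be a vertex with link $L$. The kernel of $H_1(M[A])\to H_1(M[A\cup\{x\}])$ is the image of $H_1(L[A])$. The graph of $L[A]$ is chordal, so $H_1(L[A])$ is generated by 3-cycles, and these bound triangles of $M[A]$. Hence the kernel is zero. Adding vertices one at a time, we get injectivity in degree 1.

Let $B$ be the complement of $A$. Poincar\'e--Lefschetz duality identifies the map $H_{j+1}(M)\to H_{j+1}(M,M[A])$ with the restriction $H^{3-j}(M)\to H^{3-j}(M[B])$. So injectivity for $A$ in degree $j$ is equivalent to injectivity for $B$ in degree $3-j$. This settles degrees 2 and 3.
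\end{proof}

The counting in the next proof uses the averaging over vertex orders of Bagchi and Datta \cite{BD}, evaluated for chordal graphs as in Codenotti, Santos and Spreer \cite{CSS}.

\begin{proof}[Proof of Theorem $\ref{theo:char}$]
The ``if'' part is Lemma \ref{lem:tight}. Let $M$ be $\FF$-tight. By Theorem \ref{theo:BDS}, it is neighbourly and $\FF$-orientable, and each induced cycle $C$ of a vertex link gives an induced neighbourly surface $S$. If $C$ is a 3-cycle, then $S$ is the boundary of a tetrahedron, so $C$ bounds a triangle. Suppose that $C$ is longer. Then $S$ is not a sphere. It is $\FF$-tight, being induced in $M$, and hence $\FF$-orientable. So two classes in $H^1(S;\FF)$ have a non-zero product. By tightness they extend to $M$. But products of classes of degree one vanish when $\pi_1(M)$ is free. Thus $M$ is locally chordal.

Let $L$ be the graph of the link of a vertex $x$. Since $L$ is chordal, its vertices have an ordering $y_1,\dots,y_{n-1}$ in which the earlier neighbours of each $y_i$ form a clique \cite{Di}. Let $\delta_i$ be the size of this clique. The graph $L$ is 4-connected \cite{Ba}. A 4-connected graph with more than five vertices stays 4-connected when we delete a vertex whose neighbours form a clique. Hence $\delta_1,\dots,\delta_4$ are $0,1,2,3$, and for $i\ge5$ we have $\delta_i=4+j$ with $j=j(x,i)\ge0$. In what follows, an unmarked sum runs over the $n(n-5)$ pairs $(x,i)$ with $i\ge5$.

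Now order the vertices of $M$ at random. Let $c_x$ be the number of components of the part of $L$ that precedes $x$. By tightness, adding $x$ to its predecessors raises the first Betti number by $c_x-1$, unless $x$ comes first. So $\beta_1=1+\sum_x(c_x-1)$. Also, $c_x$ is the number of $i$ such that $y_i$ precedes $x$ while its $\delta_i$ earlier neighbours all follow $x$. This event has probability $1/((\delta_i+1)(\delta_i+2))$. Taking expectations, we get
\[
\beta_1=1-\frac n5+\sum\frac1{(j+5)(j+6)},
\]
and therefore
\[
\gamma:=\binom{n-5}{2}-15\beta_1=\sum\frac{j(j+11)}{2(j+5)(j+6)} .
\]
Each term lies between $0$ and $j/7$. Thus $0\le7\gamma\le J$, where $J=\sum j$. Counting the edges of all links gives $3f_2=6n+4n(n-5)+J$. Substituting this into the Dehn--Sommerville relation $f_2-4f_1+10f_0=10(2-2\beta_1+\beta_2)$ gives $30\beta_2=J-4\gamma$. Hence $30\beta_2\ge3\gamma$.
\end{proof}

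Next we collect the summands. In $\CP_9$ and $K3_{16}$ every three vertices form a triangle. So both are locally chordal, with $g_2=6$ and $g_2=55$ respectively.

For a unit $u$ of $\ZZ_q$, let $C_u$ be the complex generated by the 4-element subsets of $\ZZ_q$ of the form $\{x,x+u,y,y+u\}$. By Gale's evenness condition it is the boundary of a cyclic 4-polytope, and so it is a neighbourly 3-sphere. For $q=7$, the union of cones over $C_1,C_2,C_3$, with three new apexes, is the triangulation $\CP_{10}$ of $\CP$ found in \cite{BK}. For $q=9$, put $\ell_i=\{i,i+3,i+6\}$ for $i\in\ZZ_3$. Let $Q$ be the union of cones over $C_1,C_2,C_4$, with three new apexes, and of the three balls $\ell_i*\partial\ell_{i+1}$.

\begin{lemma}\label{lem:blocks}
The complex $Q$ triangulates the topological manifold $(S^2\times S^2)^{\#2}$. Both $\CP_{10}$ and $Q$ are locally chordal, with $g_2(\CP_{10})=7$ and $g_2(Q)=18$.
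\end{lemma}

Triangulations of $(S^2\times S^2)^{\#2}$ with 12 vertices are known (see \cite{Sw}). What we need here is local chordality.

\begin{proof}
Call a 4-set $\{x,x+u,x+v,x+u+v\}$ a {\em parallelogram} with sides $\pm u,\pm v$. Since $q$ is odd, the set determines its sides. Every 3-subset of $\ZZ_q$, other than the $\ell_i$, lies in a parallelogram. So in both complexes every 3-set containing at most one apex is a triangle, and no two apexes are adjacent. Each link graph is therefore a clique together with at most three pairwise non-adjacent vertices joined to all of it. This gives the conditions for local chordality. The values of $(f_0,f_1)$ are $(10,42)$ and $(12,63)$.

The complex $Q$ is a union of six 4-balls. Each parallelogram lies in the boundaries of exactly two of them, one for each side. The affine group of $\ZZ_9$ permutes the six boundary spheres, so among the edges inside $\ZZ_9$ it is enough to examine $01$ and $03$. The link of $01$ consists of four discs, bounded by the cycles
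\[
2345678,\quad 2378,\quad 3467,\quad 456 .
\]
The link of $03$ consists of five discs, bounded by the cycles
\[
147,\quad 258,\quad 1284,\quad 1257,\quad 4758 .
\]
Both are 2-spheres. Hence all vertex links are closed 3-manifolds.

The link of $0$ is obtained from its induced subcomplex on $\{1,\dots,8\}$ by coning off 2-spheres. This subcomplex contains the triangles
\[
123,\ 134,\ 145,\ 156,\ 167,\ 178,\ 128,\ 137,\ 146,\ 136,
\]
which form a cone. It also contains
\[
347,\ 678,\ 268,\ 246,\ 256,\ 247,\ 235,\ 357,\ 568,\ 458,\ 238,
\]
each of which brings exactly one new edge when they are added in this order. All 28 edges have then appeared. So the link is simply connected, and hence is a 3-sphere. Since $Q$ is invariant under translations, it is a triangulated 4-manifold. It is obtained from the simply connected complex $Q[\ZZ_9]$ by attaching 4-cells, so it is simply connected. As $f_2(Q)=84+3\cdot36=192$, the Dehn--Sommerville relation gives $\beta_2=4$.

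The 27 maps $x\mapsto4^ix+a$ extend to automorphisms of $Q$, which fix the class $w_2(Q)$. Summing over this group, we represent the restriction of $w_2(Q)$ to $Q[\ZZ_9]$ by an invariant cocycle $\varphi$ mod 2. There are four orbits of triangles, represented by $012$, $013$, $023$ and $036$. The tetrahedra $0123$ and $0136$ give $\varphi(013)=\varphi(023)=\varphi(036)$. So $\varphi$ is a linear combination of the coboundaries of two 1-cochains: the constant 1, and the indicator of the edges inside the $\ell_i$. Restriction to $Q[\ZZ_9]$ is injective on $H^2$, so $w_2(Q)=0$. The intersection form is thus even, unimodular and of rank 4, and Freedman's classification \cite{FQ} completes the proof.
\end{proof}

Our next goal is the completion theorem.

\begin{theorem}\label{theo:completion}
For every $m$ there are $c_0>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $b\le c_0n^2$. Let $Y_1,\dots,Y_b$ be oriented, locally chordal triangulated $4$-manifolds, each with at most $m$ vertices. Suppose that
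\[
\binom{n-5}{2}=15g+\sum_{i=1}^b g_2(Y_i)
\]
for an integer $g$. Then the PL manifold $Y_1\#\cdots\#Y_b\#\HH{g}$ has a tight triangulation with $n$ vertices.
\end{theorem}

The construction uses only one operation. Let $M$ and $Y$ be oriented triangulated 4-manifolds. Suppose that they have $r\ge1$ pairwise disjoint common facets $D_1,\dots,D_r$, on each of which their orientations are opposite. Suppose also that every common vertex and every common edge lies in some $D_i$. We say that $(M\cup Y)\setminus\{D_1,\dots,D_r\}$ is obtained by {\em attaching} $Y$ to $M$.

\begin{lemma}\label{lem:attach}
This complex triangulates the oriented PL manifold $M\#Y\#\HH{(r-1)}$, and its value of $g_2$ is $g_2(M)+g_2(Y)+15(r-1)$. It is locally chordal if $M$ and $Y$ are.
\end{lemma}

\begin{proof}
The intersection $M\cap Y$ is the disjoint union of the simplices $D_i$. So the operation is a connected sum followed by $r-1$ orientable handle additions. The two complexes share $5r$ vertices and $10r$ edges, which gives the value of $g_2$. For $x\in D_i$, the new link graph is the union of the two old ones, and their common vertices form the clique $D_i\setminus\{x\}$. Such a union of chordal graphs is chordal, and each of its 3-cycles lies in one of the two graphs. The other links are unchanged, and no triangle is removed.
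\end{proof}

Let $\mathcal W$ be the class of oriented, locally chordal PL triangulations of $\HH{k}$ with $g_2=15k$, where $k\ge0$ is arbitrary. It is closed under attaching. It contains the boundary of the 5-simplex, and hence all stacked 4-spheres.

For a sequence of distinct vertices, let $\Sigma(v_1,\dots,v_n)$ be the stacked sphere bounding the union of the simplices $\{v_i,\dots,v_{i+5}\}$. We call $\Sigma(a_1,\dots,a_5,b_1,\dots,b_5)$ a {\em tube}. Its {\em ends} are the facets $\{a_1,\dots,a_5\}$ and $\{b_1,\dots,b_5\}$. Its {\em cross edges} are the 15 edges $a_ib_j$ with $j\le i$.

Let $F$ and $F'$ be disjoint facets of $M$ with no edge between them, and let $a\in F$, $a'\in F'$. We can attach a tube with ends $F,F'$ and with $a_5=a$, $b_1=a'$; the orientations are made to fit by interchanging $b_2$ and $b_3$ if necessary. We call this {\em joining $F$ to $F'$, exchanging $a$ and $a'$}. It has the following effects.
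\begin{itemize}
\item It creates the two disjoint facets $F-a+a'$ and $F'-a'+a$. The orientation of the first is that of $F$ with $a'$ substituted for $a$, because the other facet through $F-a$ is unchanged.
\item It creates 18 further facets, which we call {\em spare}. They cover all ten vertices.
\item Each of the ten vertices gains between one and five edges, and $a_1$ gains exactly one.
\end{itemize}

\begin{lemma}\label{lem:base}
Let $s\ge1$.
\begin{enumerate}
\item[{\rm(a)}] For $n\ge10^4s$ there is an $n$-vertex $B\in\mathcal W$ of maximum degree at most $10s+10$, with two disjoint sets $\cS_1,\cS_2$ of facets such that, for $i=1,2$, each vertex lies in between $\lfloor s/2\rfloor$ and $40s$ members of $\cS_i$, and each pair of vertices lies in at most $300$ members.
\item[{\rm(b)}] There are $B',B''\in\mathcal W$, each with a partition of its vertex set into facets, such that the disjoint union of their graphs is $10$-colourable, has minimum degree at least $s$, and has degrees with greatest common divisor $1$.
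\end{enumerate}
\end{lemma}

\begin{proof}
(a) Start with $\Sigma(1,\dots,n)$ and put $k=\lfloor n/10\rfloor$. For $0\le i<k$, call the facets $\{1,2,3,4,6\}+10i$ {\em left parts} and the facets $\{5,7,8,9,10\}+10i$ {\em right parts}. Regard each part as a queue, initially in increasing order.

In one {\em round} we match the left parts with the right parts so that there is no edge between matched parts. We then join each matched pair, exchanging the first vertices of the two queues. These vertices go to the back of their new queues, and the parts are again disjoint facets. Perform $s$ rounds. If $10\nmid n$, perform a second series of $s$ rounds, starting from the original parts shifted by $n-10k$. These are facets of $\Sigma(1,\dots,n)$ which the first series did not remove.

The degrees never exceed $10s+10$. So each part has edges to at most $100s\le k/2$ parts, and the matchings exist by Hall's theorem. Let $\cS_1$ and $\cS_2$ consist of the spare facets from the odd and the even rounds respectively. Each vertex takes part in one or two complete series, which gives the bounds for vertices. Two vertices stay in the same part for at most five rounds. Once they are adjacent and in different parts, they do not enter a common tube again in that series. So each pair is an edge of at most 12 tubes, and lies in at most $12\cdot18$ spare facets.

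(b) Take $n=10^4(s+1)$, and let $B'$ and $B''$ be the manifolds obtained after $s$ and $s+1$ rounds. In each of them the parts partition the vertex set and all degrees are at least $s$. Some vertex gains exactly one edge in the last round, so the greatest common divisor is 1. Colour the vertices by their residues mod 10. This is a proper colouring of $\Sigma(1,\dots,n)$. By induction, all left queues carry the same sequence of five colours, and all right queues carry the same sequence of the other five. So the colouring stays proper.
\end{proof}

The next lemma creates facets in prescribed positions. Given a graph $A$, we say that a set $F$ is {\em $A$-complete} to a set $T$ if the two are disjoint and every pair with one vertex in each is an edge of $A$.

\begin{lemma}\label{lem:ports}
Let $\theta>0$, let $\alpha>0$ be small in terms of $\theta$, and let $n$ be large. Let $M$ be an oriented triangulated $4$-manifold on an $n$-set $V$, let $\cS$ be a set of its facets, and let $A$ be a graph on $V$ containing no edge of $M$. Assume that
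\begin{enumerate}
\item[{\rm(i)}] each vertex lies in between $\theta n$ and $n$ members of $\cS$, and each pair in at most $300$;
\item[{\rm(ii)}] for each $T\subseteq V$ with $|T|\le50$, at least $\theta n^2$ members of $\cS$ are $A$-complete to $T$.
\end{enumerate}
Let $\cD$ be a family of oriented $5$-subsets of $V$, with each vertex in at most $\alpha n$ of them. Assume that the pairs inside these sets are all distinct and are edges neither of $M$ nor of $A$.

Then a sequence of joinings makes every member of $\cD$ a facet with its given orientation. All facets of $M$ outside $\cS$ survive. Every new edge lies in $A$ or inside a member of $\cD$, and there are at most $150\sqrt\alpha\,n$ new edges at each vertex.
\end{lemma}

\begin{proof}
We treat the sets $D=\{v_1,\dots,v_5\}\in\cD$ one at a time. For each we choose ten unused members $F_1,\dots,F_5,G_1,\dots,G_5$ of $\cS$, and we say that their vertices are {\em involved} in $D$. Call a vertex {\em heavy} if it has already been involved in at least $\sqrt\alpha\,n$ sets. We shall involve no heavy vertex outside $D$, so no vertex is ever involved more than $3\sqrt\alpha\,n$ times. All edges created for $D$ will join involved vertices, which gives the bound $150\sqrt\alpha\,n$. Since $|\cD|\le\alpha n^2/5$, there are at most $10\sqrt\alpha\,n$ heavy vertices.

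First choose $F_i$ so that $F_i\cap D=\{v_i\}$ and $F_i-v_i$ has no heavy vertex. Among the members of $\cS$ through $v_i$, at most $30\sqrt\alpha\,n$ have been used, and at most $300(10\sqrt\alpha\,n+4)$ contain a forbidden vertex. So the choice is possible by (i).

Next choose $G_1,\dots,G_5$ in turn. Let $T$ be the union of all the $F_j$ and the earlier $G_j$. We require that $G_i$ be $A$-complete to $T$, and that it contain no heavy vertex and no vertex already joined to $T$ by a new edge. At most $7510\sqrt\alpha\,n$ vertices are excluded, each lying in at most $n$ members of $\cS$. At most $2\alpha n^2$ members have been used. So the choice is possible by (ii).

For each $i$, join $F_i$ to $G_i$ so as to obtain a facet $E_i$ consisting of $v_i$ and four vertices of $G_i$. The $E_i$ are disjoint and there are no edges between them. Each pair between them is either an edge of $A$ or a pair $v_iv_j$. Write $E_1=\{v_1,w_2,\dots,w_5\}$. For $i=2,\dots,5$ in turn, join the facet $\{v_1,\dots,v_{i-1},w_i,\dots,w_5\}$ to $E_i$, exchanging $w_i$ and $v_i$. At the end $D$ is a facet. Its orientation is that of $E_1$ with each $v_i$ substituted for $w_i$, so either orientation can be obtained by numbering the $w_i$ suitably. Later steps do not remove $D$.
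\end{proof}

To use up the last edges we need a device which can either take or leave 15 prescribed edges. Compare the two tubes
\[
\Sigma(a_1,a_2,a_3,a_4,a_5,b_1,b_2,b_3,b_4,b_5),\qquad
\Sigma(a_1,a_3,a_2,a_4,a_5,b_1,b_2,b_4,b_3,b_5).
\]
They have the same edges, except that only the first has $a_3b_3$ and only the second has $a_2b_4$. They differ by a transposition in each end, so they can be oriented to agree on both ends. We call this pair of tubes a {\em switch} between the disjoint edges $a_3b_3$ and $a_2b_4$.

Let $h=\{e_1,\dots,e_{15}\}$ be a set of 15 pairs. An {\em absorber} for $h$ consists of
\begin{itemize}
\item an oriented tube on ten new vertices, with cross edges $e''_1,\dots,e''_{15}$;
\item disjoint edges $e'_1,\dots,e'_{15}$ on 30 further new vertices;
\item for each $i$, a switch between $e_i$ and $e'_i$ and a switch between $e'_i$ and $e''_i$, each with six new vertices of its own.
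\end{itemize}
It has 220 new vertices and 62 ends, and no two ends share a pair. Every edge of the absorber outside $h$ contains a new vertex. Call an edge {\em internal} if it lies neither in $h$ nor in an end. There are $30\cdot14+30=450$ internal edges.

Suppose that all 62 ends are facets of a manifold $M$, with the opposite orientations, and that no internal edge belongs to $M$. Then the absorber can be used in two ways. In the {\em idle} way, we attach for each $i$ the tube of the first switch containing $e_i'$ and the tube of the second switch containing $e_i''$. This adds exactly the internal edges. The {\em active} way is available if $M$ has no edge in $h$. Here we attach the other tube of each switch, and also the tube with cross edges $e''_i$. This adds exactly the internal edges and $h$.

\begin{proof}[Proof of Theorem $\ref{theo:completion}$]
We first arrange that the vertex set of each $Y_i$ has a partition into facets. For each original vertex $v$ in turn, pick a facet $\{v,y_1,\dots,y_4\}$ and new vertices $y_5,\dots,y_{13}$. Attach the stacked sphere bounding the union of the simplices $\{v,y_j,\dots,y_{j+4}\}$, $1\le j\le9$. The facets $\{y_5,\dots,y_9\}$ and $\{v,y_{10},\dots,y_{13}\}$, taken for all $v$, form the required partition. By Lemma \ref{lem:attach}, the PL type, the value of $g_2$ and local chordality are preserved. Now each $Y_i$ has at most $m'=\max(10m,220)$ vertices.

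Put $\varepsilon=10^{-8}/m'$. Choose $\rho>0$ small in terms of $\varepsilon$, then an integer $s'$ large in terms of $\rho$, and finally $n_0$ large in terms of $s'$. Put $c_0=\rho$ and $s=\lfloor\varepsilon n\rfloor$. Let $B,\cS_1,\cS_2$ be given by Lemma \ref{lem:base}\,(a), on an $n$-set $V$. All further manifolds will have vertex set $V$. We note the following fact.
\begin{itemize}
\item[$(*)$] If $A$ is the complement of a graph on $V$ of maximum degree at most $12\varepsilon n$, and $|T|\le50$, then at least $sn/20$ members of each $\cS_i$ are $A$-complete to $T$.
\end{itemize}
Indeed, $|\cS_i|\ge sn/11$, while at most $601\varepsilon n$ vertices have to be avoided, each lying in at most $40s$ members.

\smallskip\noindent{\em Step 1: a reserve of edges.}
Put each non-edge of $B$, independently, into a graph $R$ with probability $\rho$, into a graph $Z$ with probability $15\rho$, and otherwise into neither. Fix $T$ with $|T|\le50$. By $(*)$, the expected number of members of $\cS_2$ which are $R$-complete to $T$ is at least $\rho^{250}sn/20$. Changing the choices for the pairs between $T$ and one vertex outside $T$ changes this number by at most $40s$. By the bounded differences inequality \cite{Mc}, the probability that it falls below half its expectation is exponentially small in $n$. There are only polynomially many sets $T$. Using Chernoff's bound as well, we can therefore fix $R$ and $Z$ so that $R\cup Z$ has maximum degree at most $20\rho n$, $|Z|\ge14|R|$, and
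\begin{itemize}
\item[$(**)$] for every $T$ with $|T|\le50$, at least $\rho^{250}sn/40$ members of $\cS_2$ are $R$-complete to $T$.
\end{itemize}
Write $R=\{r_1,\dots,r_t\}$. After discarding some edges of $Z$, split it into sets $Z_1,\dots,Z_{t-1}$ of size 14, and put $Z_0=Z_t=\emptyset$. Call a set of 15 pairs {\em admissible} if it lies in $Z_{i-1}\cup\{r_i\}\cup Z_i$ for some $i$.

\smallskip\noindent{\em Step 2: placing the summands and the absorbers.}
We place in $V$ a copy of each $Y_i$, and an absorber for each admissible set $h$. Call these the {\em objects}, and call the vertices of $h$ the {\em roots} of its absorber. Put $\alpha=2^{35}\rho$. There are at most $\alpha n^2$ objects, and each vertex is a root of at most $\alpha n$ of them.

Let $\Gamma$ be the graph formed by the edges of $B$, $R$, $Z$ and the objects placed so far. For the next object, choose its vertices other than roots one at a time. Each must be distinct from, and non-adjacent in $\Gamma$ to, the roots and the vertices already chosen for this object. It must also have been chosen fewer than $\sqrt\alpha\,n$ times before. Then each vertex belongs to at most $3\sqrt\alpha\,n$ objects, so the maximum degree of $\Gamma$ stays below $12\varepsilon n$. At each choice at most $2m'(12\varepsilon n+1)+m'\sqrt\alpha\,n<n$ vertices are excluded, so all the objects can be placed. Apart from the admissible sets themselves, their edges are all distinct and lie outside $B\cup R\cup Z$. From now on $\Gamma$ denotes the final graph.

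Let $\cD_1$ consist of the ends of all absorbers and the facets in the partitions of all $Y_i$, with their orientations reversed. Each vertex lies in at most $186\sqrt\alpha\,n$ members of $\cD_1$. By $(*)$, Lemma \ref{lem:ports} applies to $B$, $\cS_1$, the complement of $\Gamma$ and $\cD_1$, with $\theta=\varepsilon/30$. We obtain $M_1\in\mathcal W$ in which all members of $\cD_1$ and $\cS_2$ are facets. Since $\rho$ is small, the union of $\Gamma$ and the graph of $M_1$ has maximum degree at most $13\varepsilon n$.

\smallskip\noindent{\em Step 3: covering most pairs.}
Take $B'$ and $B''$ from Lemma \ref{lem:base}\,(b) with $s'$ in place of $s$, and let $H$ be the disjoint union of their graphs. Let $G$ consist of all pairs lying in neither $\Gamma$ nor $M_1$, together with fewer than $f_1(H)$ edges of $R$, chosen so that $f_1(H)$ divides $f_1(G)$. By Theorem \ref{theo:GKLMO}, $G$ is the edge-disjoint union of the graphs of some copies of $B'$ and $B''$. Each vertex lies in at most $n/s'$ of these copies.

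Let $\cD_2$ consist of the facets in the partitions of all these copies, with their orientations reversed. By $(**)$, Lemma \ref{lem:ports} applies to $M_1$, $\cS_2$, $R\setminus G$ and $\cD_2$, with $\theta=\varepsilon\rho^{250}/100$ and with $1/s'$ in the role of $\alpha$. (The edges of $R\cap G$ affect only $O(n)$ members of $\cS_2$.) In the resulting manifold all members of $\cD_1\cup\cD_2$ are facets. Attach to it all the copies of $B'$ and $B''$, and all the $Y_i$. This is allowed because, at the time of its attachment, each of them shares with the manifold only the edges inside the facets of its partition.

Call the result $M_2$. Its non-edges are the internal edges of the absorbers, the edges of $Z$, and a subset $R'$ of $R$.

\smallskip\noindent{\em Step 4: covering the remaining pairs.}
The number of non-edges of $M_2$ is $\binom{n-5}{2}-g_2(M_2)$. By Lemma \ref{lem:attach} and the hypothesis, it is divisible by 15. Each absorber has 450 internal edges, so 15 divides $|R'\cup Z|$.

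We claim that $R'\cup Z$ has a partition into admissible sets. For $i=1,\dots,t$ in turn, let $X_i$ consist of the elements of $Z_{i-1}$ not yet used, together with $r_i$ if $r_i\in R'$. Then $|X_i|\le15$. If $X_i\neq\emptyset$, complete it to a 15-set with elements of $Z_i$. For $i=t$, divisibility forces $|X_t|\in\{0,15\}$. This proves the claim.

Use the absorbers of the sets in this partition in the active way, and all other absorbers in the idle way. We obtain a neighbourly, oriented, locally chordal manifold $M$ on $V$, which is tight by Lemma \ref{lem:tight}. By Lemma \ref{lem:attach}, it triangulates $Y_1\#\cdots\#Y_b\#\HH{k}$ for some $k$ with $g_2(M)=15k+\sum_ig_2(Y_i)$. Since $g_2(M)=\binom{n-5}{2}$, we have $k=g$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{theo:exact}$]
Put $j=\binom{n-5}{2}-15g-6b$, so that $0\le j\le b$. Take $j$ copies of $\CP_{10}$ and $b-j$ copies of $\CP_9$. Orient $b^+$ of these as $\CP$ and the others as $\CPb$. By Lemma \ref{lem:blocks}, their values of $g_2$ add up to $6b+j$. Now apply Theorem \ref{theo:completion} with $m=10$.
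\end{proof}

\begin{proof}[Proof of Theorem $\ref{theo:main}$]
Put $b=\beta_2(N)$. The intersection form of $N$ is odd. It is diagonalizable, by the classification of indefinite unimodular forms and by Donaldson's theorem \cite{Do} in the definite case. So, by Freedman's theorem \cite{FQ}, $N$ is homeomorphic to a connected sum of $b$ copies of $\CP$ and $\CPb$.

The hypothesis gives $g\ge36/c^2$. If $c$ is small and $\binom x2\le15g+7b$, then
\[
\binom{x+1}2-\binom x2=x\le\sqrt{30g+14b}+1\le6\sqrt g .
\]
Hence the interval $[15g+6b,\,15g+7b]$ contains $\binom{n-5}{2}$ for at least $\lfloor b/(6\sqrt g)\rfloor$ values of $n$. Each of them satisfies $n^2\ge30g$. So $n\ge n_0$ and $b\le c_0n^2$ if $c$ is small enough, and Theorem \ref{theo:exact} applies.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{coro:sharp}$]
Let $g=\lfloor\binom x2/15\rfloor+1$, so that $\sqrt g\sim x/\sqrt{30}$. For large $x$ we have $\binom x2<15g$ and $\binom{x+1}{2}\ge15g+x-15>15g+5\sqrt g$. So no $n$ satisfies the inequalities of Theorem \ref{theo:char}.
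\end{proof}

\begin{proof}[Proof of Corollary $\ref{coro:stable}$]
Clearly (b) implies (a). If (a) holds, then $N\#\HH{g}$ is smoothable. So the Kirby--Siebenmann invariant of $N$ vanishes. The intersection form of $N$ is diagonalizable as above, since the theorem of \cite{Do} holds for all fundamental groups. By Freedman's theorem, $N$ is a connected sum of copies of $\CP$ and $\CPb$. This gives (c).

Assume (c). Then $N$ is such a connected sum, with $b\ge1$ summands. The residues of $\binom x2$ mod 15 are $0,1,3,6,10,13$, and each occurs for infinitely many $x$. Some integer in $[6b,7b]$ has one of these residues: take 6 if $b=1$ and 13 if $b=2$, and note that any four consecutive integers contain one. So Theorem \ref{theo:exact} applies for infinitely many $n$, which gives (b).
\end{proof}

\begin{proof}[Proof of Corollary $\ref{coro:spin}$]
By Rokhlin's theorem, $|\sigma|=16a$ for an integer $a$. Then $\beta_2=22a+4j$ with $j\ge44$. For $0\le i\le4$, take $a+i$ copies of $K3_{16}$ with one orientation, $i$ copies with the other, and $j-11i$ copies of $Q$. By Lemma \ref{lem:blocks}, their connected sum has an even indefinite form of rank $\beta_2$ and signature $\pm\sigma$. So it is homeomorphic to $N$ by Freedman's theorem. The values of $g_2$ add up to $55a+18j-88i$. Modulo 15, these five sums form an arithmetic progression with difference 2, and every such progression meets $\{0,1,3,6,10,13\}$. Hence, for a suitable $i$, Theorem \ref{theo:completion} applies with $m=16$ for infinitely many $n$.
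\end{proof}

\end{document}
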